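\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[text={152mm,225mm},centering]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}\newcommand{\ph}{\varphi}
\newcommand{\rs}{{\mathrm s}}\newcommand{\ru}{{\mathrm u}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\Id}{\operatorname{Id}}\newcommand{\Int}{\operatorname{int}}
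\newcommand{\step}[1]{\medskip\noindent\textbf{#1)}\ }

\begin{document}

\begin{center}
{\huge Wandering domains can be dense\\[.6ex] between the KAM tori}

\vspace{.5cm}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Herman conjectured that the non-wandering set of the $N$-body problem is
nowhere dense, although KAM tori fill a set of positive measure. We show
that this picture occurs arbitrarily close to a convex integrable system.
For $n\ge4$ we construct uniformly small Gevrey perturbations of the
integrable twist map of $\T^n\times\R^n$ which keep most of its invariant
tori, and for which an open and dense set of orbits is bi-asymptotic to
infinity.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the topological size of the set of orbits that escape
to infinity in a nearly integrable Hamiltonian system. In measure this set
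is small: if the integrable part is non-degenerate, most initial conditions
lie on KAM tori. But the tori given by KAM theory form a nowhere dense set.
With three or more degrees of freedom they do not separate the energy
levels, so they do not obviously prevent an open and dense set of orbits
from escaping.

Herman, following Birkhoff \cite{Bi}, asked whether the non-wandering set
of the $N$-body problem is nowhere dense on every energy level. He called
this the oldest open question in dynamical systems \cite{He}. The planetary
problem has a set of positive measure of invariant tori \cite{Fe}, so the
conjecture predicts that such tori coexist with an open and dense set of
wandering orbits. This feature is stressed in \cite{FGKR}, and \cite{CFG}
describes the state of the problem. To our knowledge, it was not known
whether this coexistence can occur in any small perturbation of a convex
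integrable system, however specially chosen.

The known instability results are of two kinds. Those on Arnold diffusion
produce individual unstable orbits, either for typical perturbations
\cite{KZ,AD}, or with a large closure \cite{KS,GK}, or near most of the
invariant tori of a Gevrey example \cite{FS}. Wandering open sets are harder
to obtain. The first near-integrable examples are due to Marco and Sauzin
\cite{MS04}, and their size was estimated from both sides by Lazzarini,
Marco and Sauzin \cite{LMS}. These constructions follow the orbit of one
small domain, and they do not control the orbits around it. Here we control
an open subset of every open set. In informal terms, we prove the following.

\bigskip
\noindent\textbf{Theorem.} {\it In any number $N\ge5$ of degrees of freedom,
there is a quasi-convex integrable Hamiltonian with arbitrarily small Gevrey
perturbations which keep most of its invariant tori, and for which an open
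and dense set of orbits escapes to infinity, in the future and in the past,
on every energy level. In particular, the non-wandering set is nowhere
dense.}
\bigskip

Precise statements are in Section~\ref{sec:statements}. The perturbation of
the associated map is small uniformly on the whole non-compact phase space,
so the escape is not due to a large force acting far away. Nekhoroshev's
theorem for Gevrey Hamiltonians \cite{MS03} applies to these examples. It
follows that neither KAM theory nor exponential stability is an obstruction
to Herman's picture. We prove nothing about the $N$-body problem itself.

\section{Description of the construction}\label{sec:description}

This section is informal. We work with the twist map
$T_0(\theta,r)=(\theta+r,r)$ of $\A^n$, where $\A=\T\times\R$ and
$\T=\R/\Z$.

\subsection*{An accelerator and the orbits that surround it}

The wandering domains of \cite{MS04,LMS} come from Herman's synchronization
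mechanism, introduced in \cite{MS03}. One degree of freedom is used as a
clock. It contains a disc of very long period $q$, which visits a window of
fixed size once per period. At each visit a rotator receives a kick of size
$1/q$. The rotator is then governed by a rescaled standard map, and this map
has an elliptic island whose action increases at every kick. We call the
orbit of this island an \emph{accelerator}.

The accelerator is surrounded by an open zone where the dynamics is unknown
and may well include bounded islands. A dense wandering set has to penetrate
this zone. No smooth connecting lemma is available to achieve this by a
further perturbation.

\subsection*{Hyperbolic blocks inside periodic spots}

Our remedy is to put the accelerator in the central directions of a
partially hyperbolic map. We then need no information on the surrounding
zone, because every open set is stretched in another direction.

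We first perturb three of the $n$ factors so that a dense open subset of
$\A^3$ consists of periodic spots, that is, open sets on which some iterate
is the identity. Such spots were used near elliptic points in \cite{GT} and
near integrable systems in \cite{BCI}. We fill the spots densely with
\emph{blocks}. A block is the product of a disc with a piece of the
cotangent bundle of a hyperbolic surface, and in it we run the geodesic flow
very slowly. Slow geodesic flows in a six-dimensional ball were used by
Burago and Ivanov \cite{BI} to create entropy. What matters for us is that
the flow is Anosov, with no singular orbit, and that it is cut off by first
integrals. Each block then splits into invariant \emph{shells}, on each of
which the expansion is uniform.

Every shell receives its own accelerator, chosen much weaker than this
expansion. The clock lives in the disc. It is the cotangent lift of a circle
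flow with a bottleneck; such flows give isolated periodic points of any large
period, as the circle maps of \cite[Section~5.1]{FS} do.

\subsection*{Steering an open set into the accelerator}

By uniform expansion, every open set has an iterate that meets the stable
manifold of the central manifold $\cC$ lying over a closed geodesic. We
place tiny perturbations, called \emph{switches}, along countably many
geodesics homoclinic to this one, in the spirit of \cite{NT}. Each switch
gives an explicit scattering map of $\cC$, in the sense of \cite{DLS}. We
then combine scattering maps with Poincar\'e recurrence, an idea that goes
back to Brin \cite{Br} and is used for diffusion in \cite{Mo,NP,GLS}.

There is a conflict here, since we need recurrence in order to prove escape.
We resolve it by making all the switches but two periodic in the actions and
zero on the accelerator. Recurrence is used in the quotient by the integer
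translations of the actions, which has finite volume. The two remaining
switches have compact support. They are the doors into and out of the
accelerator.

\subsection*{Questions on the dimension and on analytic perturbations}

A block takes three degrees of freedom and the rotator takes one, hence the
condition $n\ge4$. For $n=1$ invariant curves rule out wandering domains.

\begin{question}
Does Theorem~\ref{thm:maps} hold for $n=2$ and $n=3$?
\end{question}

Our construction depends on periodic spots and on bump functions, and it
does not control the measure of the escaping set.

\begin{question}
Is there a real-analytic example? Is there an example in which almost every
orbit either is quasi-periodic or tends to infinity?
\end{question}

\subsection*{Plan of the paper}

The results are stated in Section~\ref{sec:statements}.
Section~\ref{sec:brick} reduces them to two propositions. The one on
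periodic spots is proved in Section~\ref{sec:spots}. The one on blocks takes
up Section~\ref{sec:block}, where the perturbation is defined, and
Section~\ref{sec:density}, where density is proved. Section~\ref{sec:flows}
passes from maps to autonomous flows. The Appendix contains the facts on
Gevrey functions that we use.

\section{Statements}\label{sec:statements}

\subsection{Notations on escaping orbits and Gevrey functions}

Hamilton's equations on $\A^n$ are $\dot\theta=\partial_rH$,
$\dot r=-\partial_\theta H$. The time-one map of a Hamiltonian $u$ is
denoted by $\Phi^u$. A function is \emph{flat} at a point if its Taylor
series vanishes there. We write $e_n$ for the last vector of the canonical
basis of $\R^n$.

\begin{definition}
A point $x$ is \emph{ballistic} for a diffeomorphism $T$ of $\A^n$ if there
are a neighbourhood $O$ of $x$ and a real $v>0$ such that
\[
\sup_{x'\in O}\ \sup_{k\in\Z}\ \big|r(T^kx')-kv\,e_n\big|<\infty .
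\]
\end{definition}

Ballistic points form an open invariant set. Each of them lies in a
\emph{wandering domain}, that is, a connected open set whose iterates are
pairwise disjoint. Indeed, we may take $O$ bounded, and then $T^kO$ misses
$O$ for all large $|k|$. Since $x$ is not periodic, shrinking $O$ takes care
of the remaining $k\ne0$.

Fix $\alpha>1$ and $L>0$. The Gevrey norm of a function $u$ on a set $E$ is
\[
\|u\|_{\alpha,L,E}=\sum_{\ell}\frac{L^{|\ell|\alpha}}{\ell!^{\alpha}}
\sup_E|\partial^\ell u| .
\]
Let $\cF$ be the Fr\'echet space of the smooth functions $f(t,\theta,r)$ on
$\T\times\A^n$ for which the following seminorms are finite:
\[
N_0(f)=\sup_{t\in\T}\|f(t,\cdot)\|_{\alpha,L,\A^n},\qquad
N_\rho(f)=\|f\|_{\alpha,L,\T\times\T^n\times\{|r|\le\rho\}}
\quad(\rho=1,2,\dots).
\]
The first one is uniform on all of $\A^n$. The others include the
derivatives in $t$.

\subsection{Hamiltonian flows}

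We use coordinates $(\theta_0,\theta,r_0,r)$ on $\A^{n+1}$ and perturb the
quasi-convex Hamiltonian $r_0+\frac12|r|^2$.

\begin{thm}\label{thm:flows}
Let $n\ge4$ and let $\cK\subset\R$ be closed and nowhere dense. Every
neighbourhood of $0$ in $\cF$ contains a function $f$ such that the flow of
$H=r_0+\frac12|r|^2+f(\theta_0,\theta,r)$ is complete and
\begin{enumerate}[(1)]
\item $f$ is flat wherever $r_1,r_2,r_3\in\cK$, so that the corresponding
tori $\T^{n+1}\times\{(r_0,r)\}$ are invariant and carry the unperturbed
motion;
\item every energy level contains an open and dense set of points whose
orbits satisfy $r(t)=tv\,e_n+O(1)$ for $t\in\R$, where $v>0$ is locally
constant and the error is locally uniform.
\end{enumerate}
In particular, on every energy level, the non-wandering set is nowhere
dense, and so is the set of points with a bounded half-orbit.
\end{thm}

For instance, $\cK$ may be the set of reals $x$ such that
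$|qx-p|\ge\kappa q^{-2}$ for all integers $q\ge1$ and $p$. Then the tori in
(1) fill a proportion $1-O(\kappa)$ of every unit cube of actions. By (2),
wandering domains accumulate at each point of each of them.

\subsection{Exact-symplectic maps}

Theorem~\ref{thm:flows} will be deduced from the following statement.

\begin{thm}\label{thm:maps}
Let $n\ge4$ and let $\cK\subset\R$ be closed and nowhere dense. Every
neighbourhood of $0$ in $\cF$ contains a function $f$ such that
\begin{enumerate}[(1)]
\item $f$ is flat wherever $r_1,r_2,r_3\in\cK$;
\item the ballistic points of the time-one map $T$ of
$\frac12|r|^2+f(t,\theta,r)$ are dense in $\A^n$.
\end{enumerate}
\end{thm}

The map $T$ is exact symplectic. As $N_0(f)\to0$, the difference $T-T_0$ and
each of its derivatives tend to $0$ uniformly on $\A^n$.

\section{The building brick: a block with dense escape}\label{sec:brick}

Put $d=n-3\ge1$ and write $\A^n=\A^3\times\A^d$, with coordinates
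$(\theta',r')$ on the second factor. Fix $1<\beta<\beta'<\alpha$. We call a
function or a map \emph{regular} if it is locally of Gevrey class $\beta$
(see Appendix~\ref{app:regular}). For $u$ on $\A^n$ we set
\[
\|u\|_*=\sup_\ell\ \ell!^{-\beta'}\sup_{\A^n}|\partial^\ell u| .
\]
This norm is finite if $u$ is regular and has compact support, or is
regular, $\Z^d$-periodic in $r'$ and compactly supported in the first
factor. We say that $u$ is \emph{carried} by an open set if it is flat at
every point outside it. The flow of $u$ then preserves this set and fixes
the points of its complement.

Let $\Sigma\subset\R^3$ be a closed real-analytic surface of genus two, with
the hyperbolic metric of its conformal class, which is analytic. Let $Y$ be
its unit cotangent bundle, $\varpi$ the Liouville form on $Y$, and $g^t$ the
geodesic flow. We identify the complement of the zero section in $T^*\Sigma$
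with $Y\times(0,\infty)$. The second coordinate $a$ is the norm of the
covector, the symplectic form is $-d(a\varpi)$, and the Hamiltonian flow of
$a$ is $(y,a)\mapsto(g^ty,a)$.

\begin{definition}
A \emph{block} is an open subset of $\A^3$ identified with
$Y\times I\times D$ by an analytic symplectic embedding of a neighbourhood
of $Y\times\bar I\times\bar D$. Here $I=(a_0,a_1)$ with $0<a_0<a_1<\infty$,
and $D\subset\R^2$ is an open disc centred at $0$.
\end{definition}

\begin{lemma}\label{lem:blocks}
Every non-empty open subset of $\A^3$ contains the closure of a block.
\end{lemma}

\begin{proof}
A tubular neighbourhood gives an analytic embedding
$\Sigma\times(-1,1)\to\R^3$. Its cotangent lift is a symplectic embedding of
$T^*\Sigma\times T^*(-1,1)$ in $\R^6$. Restrict it to a neighbourhood of
$Y\times[1,2]\times\bar D$, for a small disc $D$. The image is bounded, so a
homothety of small ratio $\mu$ sends it into a ball of any given radius.
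This multiplies the symplectic form by $\mu^2$, which we compensate by
rescaling $a$ by $\mu^2$ and $D$ by $\mu$.
\end{proof}

\begin{prop}\label{prop:block}
Let $R$ be a block, $Q\ge1$ an integer, and
$G(\theta',r')=(\theta'+Qr',r')$. For every $\eps>0$ there are functions
$u_0,u_1,u_2,u_3$ carried by $R\times\A^d$, with $\|u_j\|_*<\eps$, such that
the ballistic points of
\[
\Theta=\Phi^{u_3}\circ\Phi^{u_2}\circ\Phi^{u_1}\circ\Phi^{u_0}\circ
(\Id\times G)
\]
are dense in $R\times\A^d$.
\end{prop}

The second proposition provides room for the blocks. A point is
\emph{locally periodic} for $F$ if some iterate $F^k$, $k\ge1$, is the
identity near it. We put $\A_*=\T\times(\R\setminus\cK)$, and we regard
functions on $\T\times\A$ as functions on $\T\times\A^n$ through any one of
the factors.

\begin{prop}\label{prop:spots}
Every neighbourhood of $0$ in $\cF$ contains a function $f_*$ on
$\T\times\A$, flat for $r\in\cK$, with the following property. The time-one
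map $F$ of $\frac12r^2+f_*$ has an open, dense and invariant set
$P\subset\A_*$ of locally periodic points, and $f_*$ is regular near the
trajectories issued from $P$.
\end{prop}

\subsection{Proof that Propositions~\ref{prop:block} and~\ref{prop:spots}
imply Theorem~\ref{thm:maps}}

\step{a} Take $f_*$ small as in Proposition~\ref{prop:spots} and put
\[
H_1=\tfrac12|r|^2+\sum_{j=1}^3f_*(t,\theta_j,r_j).
\]
Its time-one map is $T_1=\hat F\times G_1$, where $\hat F=F\times F\times F$
and $G_1(\theta',r')=(\theta'+r',r')$.

Every non-empty open subset of $\A^3$ contains a smaller one, inside $P^3$,
on which an iterate of $\hat F$ is the identity. Choose there a point whose
least period $Q$ is maximal. Nearby points have the same least period. So a
small ball $Z$ around this point has disjoint iterates
$Z,\dots,\hat F^{Q-1}Z$, and $\hat F^Q=\Id$ on $Z$.

Consider families of blocks $R_\nu$ and integers $Q_\nu$ such that
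$\bar R_\nu\subset P^3$, $\hat F^{Q_\nu}=\Id$ on $R_\nu$, and all the sets
$\hat F^jR_\nu$, $0\le j<Q_\nu$, are pairwise disjoint. Take a maximal
family; it is countable. The union of the sets $\hat F^jR_\nu$ is dense in
$\A^3$. Otherwise the complement of its closure, which is open and
invariant, would contain a ball $Z$ as above, and Lemma~\ref{lem:blocks}
would give one more block.

\step{b} For each $\nu$, apply Proposition~\ref{prop:block} to
$(R_\nu,Q_\nu)$, and call the resulting objects $u_{j,\nu}$ and
$\Theta_\nu$. Fix regular functions $\vartheta_0,\dots,\vartheta_3$ of
integral one, with $\vartheta_j$ supported in $(\frac j4,\frac{j+1}4)$, and
put
\[
U_\nu=\sum_{j=0}^3\vartheta_j(t)\,u_{j,\nu},\qquad
H=H_1+\sum_\nu U_\nu^\sharp ,
\]
where $\sharp$ is the operation \eqref{eq:sharp} relative to $H_1$. By
Lemma~\ref{lem:estimate}, if the norms $\|u_{j,\nu}\|_*$ decrease fast
enough, the series converges in $\cF$ and its sum is as small as we like.
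The flow of $H_1$ preserves $\A_*^3\times\A^d$, so each $U_\nu^\sharp$
vanishes near the set where $r_1\in\cK$. Hence $f=H-\frac12|r|^2$ satisfies
(1).

\step{c} By Lemma~\ref{lem:insertion}, $T=\Xi\circ T_1$, where $\Xi$ equals
$\Phi^{u_{3,\nu}}\circ\dots\circ\Phi^{u_{0,\nu}}$ on $R_\nu\times\A^d$ and
is the identity outside these sets. By the disjointness in a), we have
$T^{Q_\nu}=\Theta_\nu$ on $R_\nu\times\A^d$. One step of $T$ changes the
actions by a bounded amount, so the points of $R_\nu\times\A^d$ that are
ballistic for $\Theta_\nu$ are ballistic for $T$. They are dense in
$R_\nu\times\A^d$, and their iterates are dense in $\A^n$. \qed

\section{Dense periodic spots for twist maps of the annulus}
\label{sec:spots}

In this section $f$ denotes a regular function with compact support in
$\T\times\A_*$, and $F$ is the time-one map of $\frac12r^2+f$. The flow
preserves $\A_*$.

A \emph{rotation annulus} is an open set $A\subset\A_*$ with regular
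symplectic coordinates $(\ph,J)\in\T\times(\text{an interval})$ and an
integer $q\ge1$, such that $A,\dots,F^{q-1}A$ are disjoint and
\[
F^q(\ph,J)=(\ph+\omega(J),J).
\]
A circle $\{J=\mathrm{const}\}$ on which $\omega$ is irrational is called an
\emph{irrational circle}. We say that $f$ is \emph{good} if the union of the
irrational circles and of the locally periodic points is dense in $\A_*$.
This union is invariant and is dense in any rotation annulus. In particular
$f=0$ is good.

\subsection{Integrable modifications}

\begin{lemma}\label{lem:good}
Let $f$ be good, and let $A_1=\T\times[J_-,J_+]$ lie in a rotation annulus
$A$ of period $q$. Suppose that $f'$ has time-one map $F'=\Xi\circ F$, where
$\Xi$ is the identity outside $A_1$ and
\[
\Xi\circ F^q=\cR\circ\Phi^{e}\quad\text{on }A.
\]
Here $\cR$ is a rational rotation of $\ph$, and $e$ is a regular
$\cR$-invariant function which depends only on $J$ outside $\Int A_1$. Then
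$f'$ is good.
\end{lemma}

\begin{proof}
The union of the iterates of $A_1$ is compact and invariant under both maps,
and $F'=F$ on its complement. Locally periodic points in the complement
remain locally periodic. An irrational circle is minimal for an iterate of
$F$, so if it meets the complement it is contained in it. It then remains an
irrational circle, in a thinner annulus. It is therefore enough to prove
density in $A_1$.

The interior points of the critical set of $e$ are locally periodic for
$F'$. By Sard's theorem, the non-critical points in $\Int A_1$ are limits of
points lying on closed regular level curves of $e$. Near such a curve, the
flow of $e$ has regular action-angle coordinates. Let $\cR^j$ be the first
power of $\cR$ that maps the curve to itself. It preserves each nearby level
curve and commutes with the flow, so it acts on each of them as a
translation of the angle. A thin neighbourhood of the curve is thus a
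rotation annulus of $F'$, of period $jq$.
\end{proof}

\begin{lemma}\label{lem:onespot}
Let $f$ be good and $O\subset\A_*$ a non-empty open set. There is a good
$f'$, arbitrarily close to $f$ in $\cF$, whose time-one map has a locally
periodic point in $O$, and such that $f'=f$ on all the trajectories issued
from locally periodic points of $F$.
\end{lemma}

\begin{proof}
We may assume that $O$ has no locally periodic point. It then contains a
segment $\{\ph_0\}\times I'$ of a rotation annulus $A$. We shall compose $F$
with maps generated by Hamiltonians $U$, each of which is a small multiple
of a fixed regular function with compact support in $(0,1)\times A$. By
Lemma~\ref{lem:insertion} this amounts to adding $U^\sharp$ to $f$, which is
a small change in $\cF$. If the support of $U$ contains no locally periodic
point, then $U^\sharp$ vanishes on the trajectories of such points.

\step{a} If $\omega$ is constant on $I'$, it is irrational there. We then
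compose $F$ with the time-one map of a small non-zero function of $J$
supported in $I'$. By Lemma~\ref{lem:good} the result is good. So we may
assume that $\omega$ is not constant on $I'$.

Choose $J_1\in I'$ where $\omega(J_1)$ is rational and $\omega'(J_1)\ne0$.
Shrink $A$ around $\{J=J_1\}$ so that $\omega'\ne0$ on it. Now $A$ has no
locally periodic point. On $A$ we have $F^q=\cR\circ\Phi^{e_0}$, where $\cR$
is the rotation by $\omega(J_1)$ and
\[
e_0(J)=\int_{J_1}^J\big(\omega-\omega(J_1)\big)=\pm\tfrac12\varrho(J)^2
\]
for a regular coordinate $\varrho$ near $J_1$. The functions
$\xi=(\ph-\ph_0)/\varrho'(J)$ and $\varrho$ are symplectic coordinates near
the point $x_0=(\ph_0,J_1)\in O$.

\step{b} Let $V$ be a regular $\cR$-invariant function with compact support
in $A$, equal to $\pm\frac12\xi^2$ near $x_0$. For a large integer $N$, put
$e=e_0+(2\pi/N)^2V$. The map $\Xi=\Phi^{e}\circ\Phi^{-e_0}$ is the time-one
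map of
\[
(2\pi/N)^2\,V\circ\Phi^{(t-1)e_0}.
\]
After a fixed reparametrization of time, this Hamiltonian has the form
required above. We have $\Xi\circ F^q=\cR\circ\Phi^e$, so the new function
$f'$ is good by Lemma~\ref{lem:good}. Near $x_0$, the function $e$ is a
harmonic oscillator of period $N$. Since its flow commutes with $\cR$, the
point $x_0$ is locally periodic.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spots}}

Let $(O_j)_{j\ge1}$ be a basis of the topology of $\A_*$. Starting from
$f_0=0$, apply Lemma~\ref{lem:onespot} to $f_{j-1}$ and $O_j$ to get $f_j$.
Take the increments so small that $f_j$ converges in $\cF$ to a function
$f_*$ in the given neighbourhood. Each $f_j$ vanishes near $\{r\in\cK\}$, so
$f_*$ is flat there.

Let $P_j$ be the set of locally periodic points in $\A_*$ at step $j$. The
trajectories issued from $P_j$ fill an open subset of $\T\times\A$, on which
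all later increments vanish. Hence $f_*=f_j$ there, and the points of $P_j$
are locally periodic for the limit map. The set $P=\bigcup_jP_j$ is open and
invariant, and it meets every $O_j$. Since $\cK$ is nowhere dense, $P$ is
dense in $\A$. \qed

\section{Shells, accelerators and switches}\label{sec:block}

We now start the proof of Proposition~\ref{prop:block}. Points of
$R\times\A^d$ are written $(y,c)$, with $y\in Y$ and
\[
c=(a,z,\theta',r')\in I\times D\times\A^d.
\]
The time-one map of a Hamiltonian that depends only on $c$ has the form
\begin{equation}\label{eq:skew}
(y,c)\longmapsto\big(g^{\tau(c)}y,\ \psi(c)\big),
\end{equation}
where $\psi$ preserves $a$ and acts symplectically on the other variables.
Compositions of such maps with one another and with $\Id\times G$ have the
same form. For $\bn\in\Z^d$, we write $x+\bn$ for the point obtained from
$x$ by adding $\bn$ to $r'$.

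\subsection{Shells and invariant cones}

\step{a} On $I$, let
\[
K(a)=\exp\Big(-\big((a-a_0)(a_1-a)\big)^{-1/(\beta-1)}\Big).
\]
This function is analytic on $I$, its extension by zero is regular, and $K'$
vanishes in $I$ only at the midpoint. Let $\chi_0$ be a regular radial
function which is positive on $D$, zero outside $D$, and equal to $1$ on a
smaller concentric open disc $D^1$. We define
\[
u_0=\eps_0K(a)\chi_0(z),\qquad S_0=\Phi^{u_0}\circ(\Id\times G),
\]
with $\eps_0>0$ so small that $\|u_0\|_*<\eps$. The map $S_0$ has the form
\eqref{eq:skew} with $\tau=\tau_0:=\eps_0K'(a)\chi_0(z)$. It fixes $a$ and
rotates $z$ by an angle depending on $a$ and $|z|$. This angle is zero for
$z\in D^1$.

Exhaust $D$ by concentric open discs $D^1\Subset D^2\Subset\cdots$. Exhaust
each of the two open halves of $I$ by open intervals
$I^1\Subset I^2\Subset\cdots$. The \emph{shells} are the sets
\[
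I^1\times D^1\qquad\text{and}\qquad
(I^j\times D^j)\setminus\overline{I^{j-1}\times D^{j-1}},\quad j\ge2 .
\]
They are open, connected and pairwise disjoint, and their union is dense in
$I\times D$. Each shell $B$ is invariant under rotations of $z$ and contains
a set $I'\times D^1$, with $I'$ an open interval. Moreover $\tau_0$ does not
vanish on $\bar B$.

From now on we fix a shell $B$ and put
\[
C=B\times\A^d,\qquad M=Y\times C.
\]
It is enough to find arbitrarily small $u_1,u_2,u_3$, carried by $M$, for
which the ballistic points of $\Theta$ are dense in $M$. Indeed, we can then
sum these functions over all the shells, and the resulting map agrees on
each $M$ with the one constructed for that shell.

We assume that $\tau_0>0$ on $\bar B$. In the other case, replace $a$,
$\varpi$ and $g^t$ by $-a$, $-\varpi$ and $g^{-t}$. We put
$\tau_*=\frac12\min_{\bar B}\tau_0$.

\step{b} We use three classical facts about the geodesic flow (see
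\cite{KH}). First, the strong stable and unstable manifolds are the orbits
of the horocycle flows $h^\rs_\lambda$ and $h^\ru_\lambda$, which satisfy
\begin{equation}\label{eq:horo}
g^t\circ h^\rs_\lambda=h^\rs_{\lambda e^{-t}}\circ g^t,\qquad
g^t\circ h^\ru_\lambda=h^\ru_{\lambda e^{t}}\circ g^t .
\end{equation}
Second, the horocycle flows are minimal \cite{Hed}. Third, there is a
compact invariant set on which $g^t$ is topologically conjugate to a
suspension flow over the full shift on the symbols $0,1$.

Let $\gamma$ be the closed orbit coded by the zero sequence, and $\ell$ its
length. For $i\ge1$, let $\Gamma_i$ be the orbit coded by the sequence whose
only non-zero entries are at positions $0$ and $i$. These orbits have the
following properties.
\begin{enumerate}[(i)]
\item They are homoclinic to $\gamma$. So every $y\in\Gamma_i$ lies on the
unstable horocycle of a point $p^-(y)\in\gamma$ and on the stable horocycle
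of a point $p^+(y)\in\gamma$. We have $p^\pm(g^ty)=g^tp^\pm(y)$.
\item Every compact segment of $\Gamma_i$ has a neighbourhood that meets
$\bigcup_j\Gamma_j$ only in a slightly longer segment of $\Gamma_i$. Indeed,
a sequence with exactly two non-zero entries is isolated among the sequences
with at most two.
\item Some compact set $Y_0\subset Y\setminus\gamma$ contains a segment of
length $3\ell$ of every $\Gamma_i$. One can take the image, under the flow
for times in $[0,3\ell]$, of the set of sequences with a $1$ at position
$0$.
\end{enumerate}

Fix $\delta>0$ so small that $(p,\lambda)\mapsto h^\rs_\lambda p$ and
$(p,\lambda)\mapsto h^\ru_\lambda p$ are embeddings of
$\gamma\times[-\delta,\delta]$, and that the union $\Lambda$ of their images
is disjoint from $Y_0$. Fix a compact neighbourhood $Y_1$ of $Y_0$ disjoint
from $\Lambda$.

Put $\cC=\gamma\times C$. For $\zeta=(p,c)\in\cC$ we define the arcs
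\[
\cL^\rs(\zeta)=\{(h^\rs_\lambda p,c):|\lambda|<\delta\},\qquad
\cL^\ru(\zeta)=\{(h^\ru_\lambda p,c):|\lambda|<\delta\}.
\]
As $\zeta$ varies, they fill two embedded hypersurfaces $\cS^\rs$ and
$\cS^\ru$ of $M$.

\begin{lemma}\label{lem:cones}
There is $\eps_B>0$ such that the following holds whenever $u_1,u_2,u_3$ are
carried by $M$ and $\|u_j\|_*<\eps_B$. Let $\mathcal A\subset M$ be a
non-trivial arc of the form $\lambda\mapsto(h^\ru_\lambda y,c)$. Then all
the arcs $\Theta^k\mathcal A$, $k\ge0$, are transverse to $\cS^\rs$, and one
of them meets $\cS^\rs$. The same holds for $\Theta^{-1}$, with $\rs$ and
$\ru$ exchanged.
\end{lemma}

\begin{proof}
Let $X^\ru$ be the generator of $h^\ru$. It is transverse to the surface
$Y^\rs=\{h^\rs_\lambda p:p\in\gamma,\ |\lambda|<\delta\}$. By minimality,
every forward orbit of $X^\ru$ crosses $Y^\rs$. By compactness and
Gronwall's lemma, there are $\lambda_0,\kappa>0$ such that every curve in
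$Y$ satisfying $|\dot y-X^\ru(y)|\le\kappa$ during a time $\lambda_0$ meets
$Y^\rs$.

Let $E$ be the bundle spanned by the geodesic direction, the stable
horocycle direction and all the directions of $c$. It is the tangent bundle
of $\cS^\rs$ along $\cS^\rs$. The differential $DS_0$ preserves $E$ and
multiplies $X^\ru$ by $e^{\tau_0}\ge e^{2\tau_*}$. By the explicit form of
$S_0$, we have $\|DS_0^k|_E\|=O(k)$ as $k\to+\infty$, uniformly on
$Y\times\bar B\times\A^d$. Hence
\[
|w|'=\sum_{k\ge0}e^{-k\tau_*}|DS_0^kw|
\]
is a continuous norm on $E$, periodic in $r'$. It satisfies $|w|'\ge|w|$ and
$|DS_0w|'\le e^{\tau_*}|w|'$. So $DS_0$ maps the cone
\[
\{sX^\ru+w:\ w\in E,\ |w|'\le\kappa|s|\}
\]
into the cone of aperture $e^{-\tau_*}\kappa$.

If $\eps_B$ is small, $\Theta$ is uniformly $C^1$-close to $S_0$. Then
$D\Theta$ preserves the cone and multiplies $|s|$ by at least $e^{\tau_*}$.
The arcs $\Theta^k\mathcal A$ are tangent to the cone, hence transverse to
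$\cS^\rs$. Parametrize them so that $s=1$. For large $k$ the parameter
interval is longer than $\lambda_0$, so the projection of the arc to $Y$
meets $Y^\rs$. As $M$ is invariant, the arc meets $\cS^\rs=Y^\rs\times C$.
The proof for $\Theta^{-1}$ is the same.
\end{proof}

\subsection{The accelerator}

Recall that $B\supset I'\times D^1$. Choose in $I'$ a non-trivial compact
interval $I_*$, a regular function $\chi$ with compact support in $I'$ and
equal to $1$ near $I_*$, and an open interval $I_0$ disjoint from the
support of $\chi$. Put
\[
C_0=I_0\times D^1\times\A^d .
\]

\begin{lemma}\label{lem:accelerator}
There are arbitrarily small functions $u_1,u_2$, carried by $M$ and
independent of $y$ and $r'$, and a closed set $W\subset C$ invariant under
$\Z^d$, with the following properties.
\begin{enumerate}[(1)]
\item The map $S=\Phi^{u_2}\circ\Phi^{u_1}\circ S_0$ has the form
\eqref{eq:skew}, with $\tau\ge\tau_*$ on $C$. It commutes with the
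translations by $\Z^d$.
\item We have $\psi(W)=W$, and there is $v>0$ such that
$|r'(\psi^kc)-r'(c)-kv\,e_n|\le2$ for all $c\in W$ and $k\in\Z$.
\item The set $C\setminus W$ is connected. Near some point $c_*$, the set
$W$ is defined by the inequality $a\ge a(c_*)$.
\item The set $C_0$ is disjoint from $W$, and on $Y\times C_0$ we have
\begin{equation}\label{eq:quiet}
S(y,a,z,\theta',r')=\big(g^{\eps_0K'(a)}y,\ a,\ z,\ \theta'+Qr',\ r'\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\step{a} \emph{The clock.} Take an annulus in $D^1$ with analytic symplectic
coordinates $(\ph,J)\in\T\times(-J_0,J_0)$. Let $\chi_1(J)$ be regular,
compactly supported and equal to $1$ near $0$. Let $m(\ph)\ge0$ be regular,
with $m=1$ on $[-\frac14,\frac14]$ and $m(\frac12)=0$. Fix a small
$\mu\in(0,\frac18)$. The integral $\int_\T d\ph/(\mu m+\nu)$ tends to
infinity as $\nu\to0^+$. So for every large integer $q$ it equals $q$ for
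some $\nu=\nu_q>0$, and $\nu_q\to0$. We set
\[
u_1=\chi(a)\,\chi_1(J)\,J\,\big(\mu\,m(\ph)+\nu_q\big).
\]
For $a\in I_*$ and $J$ near $0$, the motion of $z$ is the cotangent lift of
the circle flow $\dot\ph=\mu m+\nu_q$, which has period $q$. Its time-$q$
map is therefore the identity near $\{J=0\}$.

Let $z_j$ be the position at time $j$ of the point $z_0=(0,0)$. For
$0<j<q$, the angle of $z_j$ lies in $[\mu+\nu_q,\,1-\mu-\nu_q]$. Let
$\chi_2(z)$ be a regular function independent of $q$, equal to $1$ near
$z_0$, and compactly supported in the part of the annulus where
$|\ph|<\mu$. Let $\Delta_0$ be a closed disc around $z_0$, and $\Delta_j$
its position at time $j$. If $\Delta_0$ is small enough, the discs
$\Delta_0,\dots,\Delta_{q-1}$ are disjoint, $\chi_2=1$ near $\Delta_0$, and
$\chi_2=0$ near the other ones.

\step{b} \emph{The kick.} Let $V$ be a regular function on $\T$ with
$V(\theta)=\theta^2-\theta$ near $0$, and set
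\[
u_2=\frac1{qQ}\,\chi(a)\,\chi_2(z)\,V(\theta_n).
\]
Choosing first $\mu$ small and then $q$ large makes $\|u_1\|_*$ and
$\|u_2\|_*$ as small as we like. This gives (1).

Let $a\in I_*$ and $z\in\Delta_0$. Under $\psi$, the point $z$ runs through
the discs $\Delta_j$, and $u_2$ acts only at the $q$th step. So $\psi^q$
fixes $a$, $z$ and $r_4,\dots,r_{n-1}$. In the variables $\theta=\theta_n$
and $\varrho=qQr_n$, it is given by
\[
(\theta,\varrho)\longmapsto
\big(\theta+\varrho,\ \varrho-V'(\theta+\varrho)\big).
\]
For $(\theta,\varrho)$ small and $j\in\Z$, this map sends
$(\theta,j+\varrho)$ to $(\theta+\varrho,\ j+1-2\theta-\varrho)$. The linear
map $(\theta,\varrho)\mapsto(\theta+\varrho,-2\theta-\varrho)$ preserves the
quadratic form $\theta^2+(\theta+\varrho)^2$. If $E_0$ is a small closed
ellipse defined by this form, $\psi^q$ therefore maps $E_0+(0,j)$ onto
$E_0+(0,j+1)$.

\step{c} Let $Z\subset\A^d$ be the set defined by
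$(\theta_n,qQr_n)\in E_0+(0,\Z)$, and put
\[
W=\bigcup_{j=0}^{q-1}I_*\times\Delta_j\times G^j(Z).
\]
This set is closed and $\Z^d$-invariant. By b), it satisfies (2) with
$v=1/(q^2Q)$. Property (4) is clear. For $c_*$ we can take any point with
$a=\min I_*$, $z\in\Int\Delta_0$ and $(\theta',r')\in\Int Z$.

It remains to check connectedness. The sets $I_*\times\Delta_j$ are finitely
many disjoint compact solid cylinders in the connected open set
$B\subset\R^3$. So their complement $B'$ in $B$ is connected, and so is
$B'\times\A^d\subset C\setminus W$. Any other point of $C\setminus W$ has
$(a,z)\in I_*\times\Delta_j$ and $(\theta',r')\notin G^j(Z)$ for some $j$.
It is joined to $B'\times\A^d$ within $C\setminus W$ by moving $a$ alone.
\end{proof}

We fix such $u_1,u_2$, smaller than $\eps_B$ and than the bound prescribed
for the shell. A check accent denotes the quotient by $\Z^d$. Thus $\check
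C=B\times\T^{2d}$, which has finite volume.

\subsection{The switches}

Fix $b>0$ with $2b<\min(\tau_*,\ell)$, and a finite set $\Pi\subset\gamma$
such that the arcs $\{g^tp:|t|<b\}$, $p\in\Pi$, cover $\gamma$. We give
$(-b,b)\times C$ the symplectic form which is the sum of $dt\wedge da$ and
the standard form on $D\times\A^d$.

\step{a} \emph{The Hamiltonians.} Let $\cH$ be a countable family of regular
functions with compact support in
$(-b,b)\times(\check C\setminus\check W)$, whose differentials at each point
of this open set are dense in the cotangent space. Products of bump
functions with linear functions with rational coefficients, in local
coordinates, provide such a family. We lift these functions to
$(-b,b)\times C$.

List the triples $(w,p,\pm)\in\cH\times\Pi\times\{+,-\}$ in a sequence
indexed by $i\ge3$, in such a way that each triple occurs infinitely often.
If $(w,p,\pm)$ has index $i$, we put $w_i=w$ and choose $y_i\in\Gamma_i$
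such that
\[
p^\pm(y_i)=p,\qquad\{g^ty_i:|t|\le b\}\subset Y_0 .
\]
This is possible by (i) and (iii).

For $i=1,2$, we choose $y_i\in\Gamma_i$ subject only to the second
condition. We let $w_1=-w_2$ be a regular function with compact support in
$(-b,b)\times C$, equal to $-t$ near $(0,c_*)$. Near this point the flow of
$w_1$ is $\dot a=1$, so it enters $W$, while the flow of $w_2$ leaves $W$.
In all cases we write $p_i^\pm=p^\pm(y_i)$.

\step{b} \emph{The boxes.} Take an analytic Darboux chart for $\varpi$ at
$y_i$ and extend it by the flow. We get a flow box
\[
O_i=\{|t|<b,\ \xi^2+\eta^2<\rho_i^2\},\qquad\varpi=dt+\eta\,d\xi,
\]
whose axis $\{\xi=\eta=0\}$ is $\{g^ty_i:|t|<b\}$. By (ii), we can choose
the radii $\rho_i$ one after the other so that:
\begin{itemize}
\item the closures $\bar O_i$ are pairwise disjoint and lie in $Y_1$;
\item $\bar O_i\cap\Gamma_j=\emptyset$ for $j\ne i$, and $O_i\cap\Gamma_i$
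is the axis of $O_i$.
\end{itemize}
Let $\zeta_i(\xi,\eta)$ be regular, compactly supported in the disc of
radius $\rho_i$, and equal to $1$ near $0$. We define
\[
u_3=\sum_{i\ge1}\eps_i\,\zeta_i(\xi,\eta)\,w_i(t,c),
\]
where the $i$th term is extended by zero outside $O_i\times C$. The numbers
$\eps_i>0$ tend to $0$ so fast that $\|u_3\|_*$ is smaller than $\eps_B$ and
than the prescribed bound. Then $u_3$ is carried by $M$. The map $\Theta$ is
now defined on $M$, and $\Theta=\Phi^{u_3}\circ S$.

We call the $Y$-component of a point its \emph{base point}. The following
two facts are immediate.
\begin{align}
&\Theta x=Sx
&&\text{if the base point of $Sx$ is not in }\textstyle\bigcup_iO_i,
\label{eq:free}\\
&\Theta(x+\bn)=\Theta x+\bn
&&\text{if the base point of $Sx$ is not in }O_1\cup O_2 .
\label{eq:equivariant}
\end{align}
Since $Y_1$ is disjoint from $\Lambda$, it follows from \eqref{eq:horo} that
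\begin{equation}\label{eq:fibres}
\begin{aligned}
\Theta&=S &&\text{ on }\cS^\rs,&\qquad
S\,\cL^\rs(\zeta)&\subset\cL^\rs(S\zeta),\\
\Theta^{-1}&=S^{-1} &&\text{ on }\cS^\ru,&
S^{-1}\cL^\ru(\zeta)&\subset\cL^\ru(S^{-1}\zeta).
\end{aligned}
\end{equation}

\step{c} \emph{The scattering maps.} For $|t|<b$ and $c\in C$, put
\[
\sigma_i(g^tp_i^-,c)=(g^{t'}p_i^+,c'),\qquad\text{where }
(t',c')=\Phi^{\eps_iw_i}(t,c).
\]
Each $\sigma_i$ is a homeomorphism between two open subsets of $\cC$. For
$i\ge3$ it commutes with $\Z^d$. Since $\eps_1$ and $\eps_2$ may be taken
small, the choice of $w_1$ and $w_2$ gives
\begin{equation}\label{eq:doors}
\text{$\sigma_1$ and $\sigma_2^{-1}$ each send some point of
$\gamma\times(C\setminus W)$ into $\gamma\times\Int W$.}
\end{equation}

\begin{lemma}\label{lem:scattering}
For every $\zeta$ in the domain of $\sigma_i$, there is a point $x$ whose
$\Theta$-orbit lies in $\Gamma_i\times C$ and such that, for all large $l$,
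\[
\Theta^{-l}x\in\cL^\ru(S^{-l}\zeta),\qquad
\Theta^lx\in\cL^\rs(S^l\sigma_i\zeta).
\]
\end{lemma}

\begin{proof}
Over $O_i$ we have $-d(a\varpi)=dt\wedge da+d\xi\wedge d(a\eta)$. So $(t,a)$
and $(\xi,a\eta)$ are pairs of conjugate variables. Near $\{\xi=\eta=0\}$,
the function $u_3$ equals $\eps_iw_i(t,c)$. Hence its flow preserves this
submanifold and restricts there to the flow of $\eps_iw_i$.

Write $\zeta=(g^tp_i^-,c)$, and put $x_0=(g^ty_i,c)$ and
$x=\Phi^{u_3}x_0=(g^{t'}y_i,c')$. Each step of $S$ moves the base point
along $\Gamma_i$ by a time at least $\tau_*>2b$. So the base points of
$S^{-l}x_0$ and $S^lx$, for $l\ge1$, lie on $\Gamma_i$ and outside all the
boxes. By \eqref{eq:free}, we get $\Theta^{-l}x=S^{-l}x_0$ and
$\Theta^lx=S^lx$ for $l\ge1$.

The point $x_0$ has the same $c$ as $\zeta$, and its base point is on the
unstable horocycle of $g^tp_i^-$. The point $x$ has the same $c'$ as
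$\sigma_i\zeta$, and its base point is on the stable horocycle of
$g^{t'}p_i^+$. The conclusion follows from \eqref{eq:skew} and
\eqref{eq:horo}.
\end{proof}

\section{Steering lemma and density of the ballistic points}
\label{sec:density}

To a $\Theta$-invariant open set $V\subset M$ we attach two subsets of
$\cC$:
\begin{align*}
V^\rs&=\{\zeta\in\cC:\ V\text{ meets }\cL^\rs(S^k\zeta)
\text{ for some }k\ge0\},\\
V^\ru&=\{\zeta\in\cC:\ V\text{ meets }\cL^\ru(S^{-k}\zeta)
\text{ for some }k\ge0\}.
\end{align*}
They are open, and they are $S$-invariant by \eqref{eq:fibres}. If $V$ is
not empty, then neither are they, by Lemma~\ref{lem:cones}. We denote by
$\pi$ the projections $\cC\to C$ and $\check\cC\to\check C$. They are open
maps, and they are closed maps because $\gamma$ is compact.

\subsection{Steering lemma}

The next lemma says that an open set which is not confined to the
accelerator can be led almost anywhere in the region $C_0$, where the
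dynamics is explicit.

\begin{lemma}\label{lem:steering}
Let $V\subset M$ be open and invariant. If $V^\rs$ is not contained in
$\gamma\times W$, then $\pi(V^\rs)\cap C_0$ is open and dense in $C_0$. The
same holds for $V^\ru$.
\end{lemma}

Its proof is in Section~\ref{sec:pfsteering}. It rests on the following form
of the inclination lemma.

\begin{lemma}\label{lem:inclination}
Let $\zeta\in V^\rs$. Suppose that $S^{k_j}\zeta+\bn_j\to\zeta'\in\cC$, with
$k_j\to+\infty$ and $\bn_j\in\Z^d$.
\begin{enumerate}[(1)]
\item For every $l\ge0$, every compact subarc of $\cL^\ru(S^{-l}\zeta')$ is
a uniform limit of arcs contained in $V+\bn_j$.
\item If $i\ge3$ and $\zeta'$ is in the domain of $\sigma_i$, then
$\sigma_i\zeta'$ is a limit of points of $V^\rs+\bn_j$.
\end{enumerate}
The same holds for $V^\ru$, with $S^{-1}$, $\cL^\rs$ and $\sigma_i^{-1}$ in
place of $S$, $\cL^\ru$ and $\sigma_i$.
\end{lemma}

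\begin{proof}
(1) Replacing $k_j$ by $k_j-l$, we may assume that $l=0$. Replacing $\zeta$
by an iterate, we may assume that $\zeta=(p,c)$ and
$(h^\rs_{\lambda_1}p,c)\in V$, with $|\lambda_1|<\delta$. Let
\[
t_j=\sum_{k=0}^{k_j-1}\tau(\psi^kc)\ge k_j\tau_* .
\]
For large $j$, the arc
$\lambda\mapsto(h^\ru_{\lambda e^{-t_j}}h^\rs_{\lambda_1}p,\ c)$,
$|\lambda|<\delta$, lies in $V$. By \eqref{eq:horo}, the geodesic flow
carries its base points in time $t$ to
\[
h^\ru_{\lambda e^{t-t_j}}\,h^\rs_{\lambda_1e^{-t}}\,g^tp .
\]
For $0\le t\le t_j$, one of the two horocycle parameters is at most
$\delta e^{-t_j/2}$. So these points stay within distance $O(e^{-t_j/2})$ of
$\Lambda$, and they avoid $Y_1$ when $j$ is large. By \eqref{eq:free},
$\Theta^{k_j}=S^{k_j}$ on the arc. Its image lies in $V$. After translation
by $\bn_j$, it converges uniformly to $\cL^\ru(\zeta')$.

(2) Let $x$ be the point given by Lemma~\ref{lem:scattering} for $\zeta'$,
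and fix $l$ large. Take a short subarc $\mathcal A$ of
$\cL^\ru(S^{-l}\zeta')$ around $\Theta^{-l}x$. By Lemma~\ref{lem:cones},
$\Theta^{2l}\mathcal A$ crosses the hypersurface $\cS^\rs$ transversally at
$\Theta^lx$. By (1), $\mathcal A$ is a uniform limit of arcs
$\mathcal A_j\subset V+\bn_j$. For large $j$, the arc
$\Theta^{2l}\mathcal A_j$ therefore meets $\cS^\rs$, at points $x_j$ which
can be chosen to tend to $\Theta^lx$.

The orbit of $x$ lies over $\Gamma_i$, which is disjoint from
$\bar O_1\cup\bar O_2$. So \eqref{eq:equivariant} applies during the first
$2l$ steps near $\Theta^{-l}x$. If $\mathcal A$ is short enough, this gives
$x_j\in V+\bn_j$. Write $x_j\in\cL^\rs(\zeta'_j)$. Then
$\zeta'_j\in V^\rs+\bn_j$ and $\zeta'_j\to S^l\sigma_i\zeta'$. We conclude by
applying $S^{-l}$.

The argument for $V^\ru$ is the same with time reversed.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:block}}

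\step{a} Let $\rho_0$ be a bound for $|r_n|$ on the supports of $w_1$ and
$w_2$. Let $\cE^+$ be the set of points of $M$ that have an iterate in
\[
(Y\times\Int W)\cap\{r_n>\rho_0+2\}.
\]
It is open and invariant. The terms of $u_3$ of index $i\ge3$ vanish near
$Y\times W$. By Lemma~\ref{lem:accelerator}(2), the forward $S$-orbit of a
point in the displayed set stays in $Y\times W$ and in $\{r_n>\rho_0\}$. So
it is also its forward $\Theta$-orbit. As $R$ is bounded, we get
\[
r(\Theta^kx)=kv\,e_n+O(1)\qquad\text{for $k\ge0$,}
\]
locally uniformly for $x\in\cE^+$. Define $\cE^-$ in the same way, with
$r_n<-\rho_0-2$. On $\cE^-$ the same estimate holds for $k\le0$. The points
of $\cE^+\cap\cE^-$ are thus ballistic. It remains to show that both sets
are dense in $M$.

\step{b} Suppose that the invariant open set $V=M\setminus\overline{\cE^+}$
is not empty. Then $V^\rs$ is not empty.

If $\zeta\in\gamma\times\Int W$, the forward orbit of a point of
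$\cL^\rs(\zeta)$ is an $S$-orbit, by \eqref{eq:fibres}. It stays in
$Y\times\Int W$ and its coordinate $r_n$ tends to $+\infty$. Hence
\begin{equation}\label{eq:captured}
\cL^\rs(\zeta)\subset\cE^+\qquad\text{for all }\zeta\in\gamma\times\Int W .
\end{equation}
It follows that $V^\rs$ is disjoint from $\gamma\times\Int W$. Since $V^\rs$
is open, it is not contained in $\gamma\times W$.

By \eqref{eq:doors}, there is $\zeta\notin\gamma\times W$ with
$\sigma_1\zeta\in\gamma\times\Int W$. The orbit given by
Lemma~\ref{lem:scattering} lies in $\cE^+$, by \eqref{eq:captured}. So
$\zeta\in(\cE^+)^\ru$, and $(\cE^+)^\ru$ is not contained in
$\gamma\times W$ either.

\step{c} By Lemma~\ref{lem:steering}, the sets $\pi(V^\rs)$ and
$\pi((\cE^+)^\ru)$ both contain an open and dense subset of $C_0$. The
function $K'$ is analytic and not constant. So we can pick in the
intersection a point $c=(a,z,\theta',r')\in C_0$ such that
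\[
1,\quad \eps_0K'(a)/\ell,\quad r_4,\ \dots,\ r_n
\]
are rationally independent. Choose $p,p'\in\gamma$ with $(p,c)\in V^\rs$ and
$(p',c)\in(\cE^+)^\ru$.

By \eqref{eq:quiet} and Kronecker's theorem, $S^{k_j}(p,c)\to(p',c)$ for
some sequence $k_j\to+\infty$. Lemma~\ref{lem:inclination}(1), with
$\bn_j=0$, gives
\[
\cL^\ru\big(S^{-l}(p',c)\big)\subset\bar V\qquad\text{for all }l\ge0 .
\]
One of these arcs meets the open set $\cE^+$. Hence $V$ meets $\cE^+$, which
is a contradiction.

So $\cE^+$ is dense in $M$. Reversing time, and using $\sigma_2^{-1}$ in
place of $\sigma_1$, shows that $\cE^-$ is dense as well. This proves
Proposition~\ref{prop:block}, subject to Lemma~\ref{lem:steering}. \qed

\subsection{Proof of Lemma~\ref{lem:steering}}\label{sec:pfsteering}

We treat $V^\rs$. For $V^\ru$, one uses the maps $\sigma_i^{-1}$ and the
triples $(w,p,+)$ in the same way.

\step{a} We begin with an observation which is valid both in $C$ and in the
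quotient $\check C$.

\smallskip\noindent
\emph{Let $\Omega$ be a connected open subset of $C\setminus W$, and let
$E\subset\cC$ be closed. Suppose that $\sigma_i\zeta\in E$ whenever $i\ge3$
and $\zeta\in E\cap(\gamma\times\Omega)$ is in the domain of $\sigma_i$. If
$\pi(E)$ meets $\Omega$, then it contains $\Omega$.}

\smallskip
Suppose not. Then the closed set $\pi(E)$ has a boundary point in $\Omega$.
Near it we can find a small closed Euclidean ball in $\Omega$ whose interior
is disjoint from $\pi(E)$ and whose boundary contains a point $c\in\pi(E)$.
Choose $(p,c)\in E$, and write $p=g^tp_*$ with $p_*\in\Pi$ and $|t|<b$.

There is $w\in\cH$ whose Hamiltonian vector field at $(t,c)$ has a
$C$-component pointing strictly into the ball. The triple $(w,p_*,-)$ has
infinitely many indices $i$, and $\eps_i\to0$. For a large such $i$, the
point $\pi(\sigma_i(p,c))$ lies in the interior of the ball. It also lies in
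$\pi(E)$, which is a contradiction.

\step{b} We now show that $V^\rs$ meets $\gamma\times C_0$. The map $S$
preserves the natural volume of $\check\cC=\gamma\times\check C$, which is
finite. By Poincar\'e's theorem, recurrent points are dense in the open set
$\check V^\rs$.

Such a point has a lift $\zeta\in V^\rs$, and $S^{k_j}\zeta+\bn_j\to\zeta$
for suitable $k_j\to+\infty$ and $\bn_j\in\Z^d$. If it is in the domain of
$\sigma_i$, with $i\ge3$, then by Lemma~\ref{lem:inclination}(2) its image
lies in the closure $E$ of $\check V^\rs$. The domain of $\sigma_i$ is open
and $\sigma_i$ is continuous, so the same is true for every point of $E$ in
this domain.

Apply a) in the quotient, with $\Omega=\check C\setminus\check W$. This set
is connected by Lemma~\ref{lem:accelerator}(3), and $\pi(E)$ meets it by
hypothesis. We find that $\pi(\check V^\rs)$ is dense in
$\check C\setminus\check W$. In particular it meets the open set
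$\check C_0$, so $V^\rs$ meets $\gamma\times C_0$.

\step{c} By \eqref{eq:quiet}, every point of $\gamma\times C_0$ is recurrent
for $S$, without passing to the quotient. Let $E'$ be the closure of $V^\rs$
in $\cC$. By Lemma~\ref{lem:inclination}(2) with $\bn_j=0$, and by
continuity, $E'$ satisfies the hypothesis of a) with $\Omega=C_0$. By b),
$\pi(E')$ meets $C_0$, so it contains $C_0$. Thus the open set
$\pi(V^\rs)\cap C_0$ is dense in $C_0$. \qed

\medskip
This completes the proof of Theorem~\ref{thm:maps}.

\section{Continuous time}\label{sec:flows}

We deduce Theorem~\ref{thm:flows}. Let $f$ and $T$ be given by
Theorem~\ref{thm:maps}, and let $H=r_0+\frac12|r|^2+f(\theta_0,\theta,r)$.
Each energy level is a graph over $\T\times\A^n$, obtained by solving for
$r_0$. In the coordinates $(\theta_0,\theta,r)$, the flow is given by
$\dot\theta_0=1$ and by the equations of the time-periodic Hamiltonian
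$\frac12|r|^2+f$. Since $N_0(f)<\infty$, the velocity $\dot r$ is bounded.
So the flow is complete, and its return map to $\{\theta_0=0\}$ is $T$.

Property (1) is the same in both theorems. The trajectories through the
ballistic points of $T$ fill an open and dense subset of the energy level.
The estimate $r(t)=tv\,e_n+O(1)$ holds along them at integer times, locally
uniformly, hence at all times. Every point of this open and dense set is
wandering, and both its half-orbits are unbounded. \qed

\appendix
\section{Gevrey estimates}

\subsection{Regular functions and maps}\label{app:regular}

A smooth function $u$ is \emph{regular} if on every compact subset of a
chart it satisfies
\[
|\partial^\ell u|\le A^{1+|\ell|}\,\ell!^{\beta}\qquad\text{for all }\ell,
\]
for some constant $A$. A map is regular if its components are. This class
contains the analytic functions and, since $\beta>1$, bump functions. It is
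stable under products, derivatives, integrals and composition. The implicit
function theorem holds in it \cite{Ko79}, and regular vector fields have
regular flows \cite{Ko80}. In particular, the action-angle coordinates of a
regular Hamiltonian near a non-critical closed level curve in the plane are
regular.

If $\beta_1<\beta_2$, then $\sum_\ell A^{|\ell|}\ell!^{\beta_1-\beta_2}$ is
finite for every $A$. So uniform Gevrey bounds of order $\beta$ imply that
$\|\cdot\|_*$ is finite, and uniform bounds of order $\beta$ or $\beta'$
imply that $\|\cdot\|_{\alpha,L}$ is finite. For instance, every regular
function with compact support in $\T\times\A$ belongs to $\cF$.

\subsection{Inserting a map at the end of a period}

The following device is a variant of the suspension of \cite{MS03}. Let $H$
be $1$-periodic in time, with a complete flow, and let $\Psi^{t,s}$ be its
flow map from time $t$ to time $s$. Let $U(t,x)$ have a complete flow and
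vanish for $t$ near $0$ and $1$. We put
\begin{equation}\label{eq:sharp}
U^\sharp(t,x)=U\big(t,\Psi^{t,1}x\big),\qquad 0\le t\le1,
\end{equation}
and extend $U^\sharp$ periodically in $t$.

\begin{lemma}\label{lem:insertion}
The time-one map of $H+U^\sharp$ is $\Phi^U\circ\Psi^{0,1}$.
\end{lemma}

\begin{proof}
Let $\Xi^t$ be the flow of $U$ starting at time $0$. Since $\Psi^{1,t}$ is
symplectic, the curve $t\mapsto\Psi^{1,t}\circ\Xi^t\circ\Psi^{0,1}(x)$
solves the equations of $H+U^\sharp$. It starts at $x$ and ends at
$\Phi^U\circ\Psi^{0,1}(x)$.
\end{proof}

\begin{lemma}\label{lem:estimate}
Let $H=H'+\frac12|r'|^2$, where $H'$ is a time-periodic Hamiltonian on
$\A^3$. Let $Z\subset\A^3$ be compact, and suppose that $H'$ is regular near
the trajectories that end in $Z$ at time $1$. Let $\vartheta$ be regular,
with compact support in $(0,1)$. Then there are constants $A_\rho$ such that
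\[
N_\rho\big((\vartheta u)^\sharp\big)\le A_\rho\|u\|_*,\qquad\rho=0,1,2,\dots,
\]
for every $u$ supported in $Z\times\A^d$.
\end{lemma}

\begin{proof}
On $\A^d$, the map $\Psi^{t,1}$ is the shear
$(\theta',r')\mapsto(\theta'+(1-t)r',r')$. On $\A^3$, it is regular near the
compact set of pairs $(t,x)$ that it sends into $Z$. So, on the support of
$(\vartheta u)^\sharp$, its derivatives of positive order in the phase
variables satisfy uniform Gevrey bounds of order $\beta$. On
$\{|r|\le\rho\}$ the same is true when derivatives in $t$ are included. In
each case, the Fa\`a di Bruno formula gives
\[
\big|\partial^\ell(\vartheta u)^\sharp\big|\le
A^{1+|\ell|}\,\ell!^{\beta'}\,\|u\|_* ,
\]
with $A$ independent of $u$. Since $\beta'<\alpha$, summing over $\ell$
gives the result.
\end{proof}

\end{document}
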